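# The Price of Differential Privacy in Online Convex Optimization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the regret of differentially private mechanisms that publish a model before each of $T$ convex Lipschitz losses in $d$ dimensions. In the batch model, privacy costs about $\sqrt d/\varepsilon$, and it has been open whether this cost is attainable online. We show that it is not, and we determine the true cost in high dimension. For $\sqrt d/\varepsilon\le T\le d/\varepsilon$, the optimal regret on streams fixed in advance is
$$\tilde\Theta\big((dT)^{1/3}/\varepsilon^{2/3}\big).$$
Both bounds are new. The lower bound applies to all $(\varepsilon,\delta)$-private mechanisms with $\delta\le 1/(1000T)$. The upper bound comes from a form of noisy gradient descent that replays old losses. With an added $\sqrt T$ term, it holds for all $d$ and $T$.

We also determine the optimal regret under pure differential privacy in high dimension, and on adaptively chosen streams for every horizon.

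## 1 Introduction

Models trained on personal data are rarely trained only once. New records arrive, the model is revised, and each revision is visible to its users. Differential privacy (DP) [DMNS06] limits what such releases reveal about any one record. In the *batch model*, an algorithm sees the whole dataset and answers once. In the *continual release model* [DNPR10, CSS10], it answers at every time step, and the whole sequence of answers must be private.

Jain, Raskhodnikova, Sivakumar and Smith [JRSS21] showed that the second model can be polynomially harder. Tracking the largest of many running sums costs a factor of $\tilde\Omega(T^{1/3})$ more error than finding it once. Their bounds concern mechanisms that must be nearly optimal on every prefix of the stream. A learner is judged instead by its *regret*, which is its total loss minus that of the best fixed model. It need not track the current optimum, so those bounds do not constrain it.

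The central regret problem is online convex optimization (OCO). Its private version was introduced by Jain, Kothari and Thakurta [JKT12]. After a series of improvements [ST13, KMS+21, AKST23, AKLT24], the best known regret is
$$\tilde O\Big(\min\Big\{d^{1/4}\sqrt{T/\varepsilon},\ \ \sqrt T+\sqrt d\,T^{1/3}/\varepsilon^{2/3}\Big\}\Big).\tag{1}$$
To our knowledge, the best lower bound is $\Omega(\sqrt T+\sqrt d/\varepsilon)$, the nonprivate regret plus the batch error [BST14]. It is attained, up to logarithmic factors, for linear losses [AS17] and for i.i.d. losses [AFKT23]. Whether it is attainable in general was left open (see [AKLT24]).

### 1.1 Our Contributions

We prove that private OCO is polynomially harder than private batch optimization. Let $K=\varepsilon T/\sqrt d$ be the horizon measured in units of the batch error. For $1\le K\le\sqrt d$, up to logarithmic factors, the optimal errors under approximate DP are
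$$\underbrace{\frac{\sqrt d}{\varepsilon}}_{\text{batch}},\qquad \underbrace{\frac{\sqrt d}{\varepsilon}\,K^{1/3}}_{\text{stream fixed in advance}},\qquad \underbrace{\frac{\sqrt d}{\varepsilon}\,K^{1/2}}_{\text{stream chosen adaptively}}.$$
For $d=T$ and $\varepsilon=1$, these are $T^{1/2}$, $T^{2/3}$ and $T^{3/4}$. The privacy term of our mechanism improves the two privacy terms in (1) by factors of $K^{1/6}$ and $d^{1/6}$, respectively. Table 1 lists all the bounds.

| | Approximate DP | Pure DP | Reference |
|---|---|---|---|
| Batch | $\tilde\Theta(\sqrt d/\varepsilon)$ | $\Theta(d/\varepsilon)$ | [BST14] |
| Nonadaptive, lower | $\tilde\Omega\big(\min\{(dT/\varepsilon^2)^{1/3},\ d^{2/3}/\varepsilon\}\big)$ | $\Omega\big(\min\{\sqrt{dT/\varepsilon},\ d^{5/4}/\varepsilon\}\big)$ | Thms. 4.1, 3.1 |
| Nonadaptive, upper | $\tilde O\big(\sqrt T+(dT/\varepsilon^2)^{1/3}\big)$ | $O(\sqrt{dT/\varepsilon})$ | Thm. 6.1, Prop. 6.2 |
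| Adaptive | $\tilde\Theta(d^{1/4}\sqrt{T/\varepsilon})$ | $\Theta(\sqrt{dT/\varepsilon})$ | Thm. 5.1, Prop. 6.2 |

*Table 1: Every entry is capped at $T$, and tildes hide logarithms of $d$, $T$ and $1/\delta$. Our lower bounds assume that $d$ exceeds a constant and $\delta\le1/(1000T)$. The rates in Proposition 6.2 were already known up to logarithms [ST13, KMS+21].*

We do not determine the nonadaptive regret in every regime. Under approximate DP, the bounds match for $T\le d/\varepsilon$, and also for $T\ge d^2/\varepsilon^4$, where the nonprivate $\Omega(\sqrt T)$ bound takes over. A gap remains between these ranges. Under pure DP, the bounds match for $T\le d^{3/2}/\varepsilon$.

Our nonadaptive lower bounds build on the idea of [JRSS21] that one stream can extract many answers about one dataset. We split the stream into $m$ phases, each of which rewards progress along a hidden direction. A private mechanism learns that direction only faintly, so it must move along a new, mostly random direction in each phase. The losses also penalize movement outside a hidden subspace. Low regret would therefore reveal many independent directions near that subspace, which privacy forbids. We cap the reward in each phase, so that a few good phases cannot compensate for the rest.

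Our mechanism is noisy gradient descent in which new losses have a large weight and old losses are replayed with a small weight. Replay removes noise from the directions in which the losses penalize it. The main step of the analysis is an invariant on the distribution of the iterate, under which the cost of the noise does not accumulate over time.

### 1.2 Further Related Work

**Continual release.** The optimal error of continual counting was recently determined [BDL26, HL26]. Separations between adaptive and nonadaptive streams are known for prediction from experts [AFKT23] and for some release problems [BGW26, LWY26]. Asi et al. [AKLT24] prove a $T^{1/3}$ lower bound for experts, restricted to mechanisms that seldom change their output.

**Lower bound techniques.** We use packing [HT10] and fingerprinting [BUV18, DSSUV15]. Lemma 4.4 is a score attack [CWZ23] on the orthogonal group. Related attacks on covariance matrices appear in [Nar23, PH24]. The potential in Lemma 4.6 is the one used for full-matrix AdaGrad [DHS11]. The adversary in Section 5 adapts that of [ABRT08].

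**Sampling and optimization.** Regularized Gibbs distributions underlie the mechanisms of [AKST23, AKLT24], and random walks were used for regret minimization in [NR10]. We analyze the gradient and noise steps separately in Wasserstein distance, as Durmus, Majewski and Miasojedow [DMM19] do for a fixed objective. We also use the stability argument of [BFGT20] and a distance penalty as in [CO18].

## 2 Definitions

Let $\mathbb B$ be the unit ball of $\mathbb R^d$. For a matrix, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_*$ denote the operator, Frobenius and nuclear norms, and $\sigma_k$ is the $k$th largest singular value. We write $a_+=\max\{a,0\}$. Throughout, $\varepsilon\in(0,1]$, and $o(\cdot)$ refers to $d\to\infty$, uniformly in the other parameters.

### 2.1 Preliminaries on Differential Privacy

Random variables $R,R'$ are *$(\varepsilon,\delta)$-indistinguishable* if $\Pr[R\in S]\le e^\varepsilon\Pr[R'\in S]+\delta$ for every event $S$, and likewise with their roles exchanged.

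**Definition 2.1.** An algorithm is *$(\varepsilon,\delta)$-DP* if its outputs on any two datasets that differ in one record are $(\varepsilon,\delta)$-indistinguishable. It is *$\rho$-zCDP* if their Rényi divergence of every order $a>1$ is at most $a\rho$.

Both notions are preserved by post-processing. Under pure DP ($\delta=0$), changing $n$ records multiplies probabilities by at most $e^{\varepsilon n}$. This is *group privacy*.

**Lemma 2.2 ([BS16]).** Adding $\mathcal N(0,\sigma^2I)$ to a vector of $\ell_2$-sensitivity $b$ is $b^2/(2\sigma^2)$-zCDP. For each pair of neighboring inputs, these divergence bounds add under adaptive composition. For $0<\delta\le1/2$ and $\rho=\varepsilon^2/(16\ln(1/\delta))$, $\rho$-zCDP implies $(\varepsilon,\delta)$-DP.

### 2.2 Problem Definition

A record is a convex 1-Lipschitz *loss* $f:\mathbb R^d\to\mathbb R$. At each time $t\in[T]$, a mechanism outputs $x_t\in\mathbb B$ and then receives $f_t$. Its regret is
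$$\sum_{t=1}^Tf_t(x_t)-\min_{u\in\mathbb B}\sum_{t=1}^Tf_t(u).$$
A batch algorithm sees all the losses first and uses a single point in place of every $x_t$.

**Nonadaptive streams.** A mechanism is *$(\alpha,T)$-accurate* if its expected regret is at most $\alpha$ on every fixed stream. It is private if the map from $(f_1,\dots,f_T)$ to $(x_1,\dots,x_T)$ satisfies Definition 2.1.

**Adaptive streams.** As in [JRSS21], an adversary chooses $f_t$ after seeing $x_1,\dots,x_t$. Accuracy must hold against every adversary. For privacy, the adversary submits two losses at one time step of its choice, and a hidden bit decides which one the mechanism receives. Its views under the two values of the bit must be close in the sense of Definition 2.1.

In either model, we can shorten the horizon by padding the stream with zero losses.

## 3 Lower Bound for Pure Differential Privacy

In this section, we prove the simpler of our two nonadaptive lower bounds. Section 4 refines its construction.

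**Theorem 3.1.** Let $d$ be sufficiently large. If a mechanism is $(\varepsilon,0)$-DP and $(\alpha,T)$-accurate on nonadaptive streams, then
$$\alpha=\Omega\big(\min\{\sqrt{dT/\varepsilon},\ d^{5/4}/\varepsilon,\ T\}\big).$$

### 3.1 Signals and a Common Comparator

A *signal* is a uniformly random vector $\theta\in[-d^{-1/2},d^{-1/2}]^d$. A *sample* from $\theta$ is a vector $z\in\{\pm d^{-1/2}\}^d$ with independent coordinates and mean $\theta$. Thus $\|z\|=1$, $\mathbb E\,\theta\theta^\top=I/(3d)$, and $\operatorname{Cov}(z\mid\theta)\preceq I/d$.

**Lemma 3.2.** Let $\theta_1,\dots,\theta_m$ be independent signals, let $\Delta=1/(6\sqrt m)$, and let $V$ be a fixed subspace of dimension at least $d/2$. There is a point $u\in V\cap\mathbb B$, determined by $V$ and the signals, such that
$$\mathbb E(\Delta-\langle z,u\rangle)_+\le4/\sqrt d$$
for each $j$, whether $z=\theta_j$ or $z$ is a sample from $\theta_j$.

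*Proof.* Let $Q$ project onto $V$, and let $\bar\theta=m^{-1/2}\sum_j\theta_j$. Set $u=Q\bar\theta$ if $\|\bar\theta\|\le1$, and $u=0$ otherwise. By Lemma A.1(2) and Chebyshev's inequality, the second case has probability at most $1/d$. Write
$$\langle z,Q\bar\theta\rangle=\frac{\theta_j^\top Q\theta_j}{\sqrt m}+\frac1{\sqrt m}\sum_{i\ne j}\theta_j^\top Q\theta_i+\langle z-\theta_j,Q\bar\theta\rangle.$$
The first term has mean $\operatorname{tr}Q/(3d\sqrt m)\ge\Delta$, and the others have mean zero. Each term has variance at most $1/d$, by Lemma A.1(2) and the covariance bounds above. The expectation in the lemma is therefore at most $3/\sqrt d+\Delta/d$. ∎

### 3.2 Proof of Theorem 3.1

Let $B=\min\{T,\lfloor d/(400\varepsilon)\rfloor\}$ and $m=\min\{\lfloor T/B\rfloor,\lfloor\sqrt d/22\rfloor\}$. Draw independent signals $\theta_1,\dots,\theta_m$ and a standard Gaussian matrix $G\in\mathbb R^{\lfloor d/2\rfloor\times d}$. Phase $j$ of the stream consists of $B$ copies of
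$$F_j(x)=\tfrac12(\Delta-\langle\theta_j,x\rangle)_++\tfrac12\|Gx\|/\|G\|.$$
By Lemma 3.2 with $V=\ker G$, the best fixed point has expected total loss at most $2Bm/\sqrt d=o(Bm\Delta)$.

Let $\bar x_j$ be the average output in phase $j$. By convexity, the mechanism loses at least $BF_j(\bar x_j)$ in that phase. Write $\bar x_j=v_j+w_j$, where $v_j$ lies in $V_j=\operatorname{span}(\bar x_1,\dots,\bar x_{j-1})$ and $w_j\perp V_j$. We have $F_j(\bar x_j)\ge\Delta/4$ unless one of three events occurs.

(a) *$\langle\theta_j,v_j\rangle>\Delta/2$.* The space $V_j$ is independent of $\theta_j$, so the projection of $\theta_j$ onto it has expected squared norm at most $m/(3d)$. Since $\|v_j\|\le1$, this event has probability at most $48m^2/d\le1/10$.

(b) *$\langle\theta_j,w_j\rangle>\|w_j\|/10$.* If phase $j$ is replaced by zero losses, then $w_j$ is independent of $\theta_j$, and the probability is at most $e^{-d/200}$ by Lemma A.1(1). By group privacy, the true probability is at most $e^{\varepsilon B-d/200}=o(1)$.

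(c) *$\|G\bar x_j\|<\|G\|\|w_j\|/10$.* With probability $1-o(1)$ we have $\|G\|\le2\sqrt d$, and then this event implies
$$\|G\bar x_j\|<\sqrt d\,\|w_j\|/5.\tag{2}$$
Suppose first that all losses are replaced by zero. The outputs are then independent of $G$, and we condition on them. Given $G\bar x_1,\dots,G\bar x_{j-1}$, the vector $G\bar x_j$ is Gaussian with covariance $\|w_j\|^2I$. By Lemma A.1(4), (2) has conditional probability at most $e^{-d/10}$. Hence (2) holds in $m/10$ or more phases with probability at most $2^me^{-dm/100}$. By group privacy, the true probability is at most $2^me^{-dm/100+\varepsilon Bm}=o(1)$.

In expectation, at least half of the phases avoid all three events. The losses are nonnegative, so
$$\alpha\ge Bm\Delta/8-o(Bm\Delta)=\Omega(B\sqrt m).$$
Substituting $B$ and $m$ proves the theorem. ∎

## 4 Lower Bound for Approximate Differential Privacy

In this section, we prove our main lower bound.

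**Theorem 4.1.** Let $d$ be sufficiently large and $\delta\le1/(1000T)$. If a mechanism is $(\varepsilon,\delta)$-DP and $(\alpha,T)$-accurate on nonadaptive streams, then
$$\alpha=\Omega\Big(\min\Big\{\frac{(dT)^{1/3}}{\varepsilon^{2/3}\log^3d},\ \frac{d^{2/3}}{\varepsilon\log^6d},\ T\Big\}\Big).$$

The construction of Section 3 needs two changes, because approximate DP permits the exact release of a value on which many records agree. First, we replace each signal by samples from it. Second, an exact hidden subspace can be recovered privately [SS21], so we replace it by a matrix whose singular values decay geometrically.

### 4.1 Fingerprinting in the Batch Model

The next two lemmas are versions of standard arguments [DSSUV15]. We prove them in the form we need.

**Lemma 4.2.** Let the records $R_1,\dots,R_n$ be independent given a variable $\omega$. Let $S=S(\omega,R_t)$ be an integrable vector with $\mathbb E[S\mid\omega]=0$. Let $W$ be the output of an algorithm with bounded range $\mathcal W$ that, for each $\omega$, is $(\varepsilon,\delta)$-DP with respect to changes of record $t$. Then
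$$|\mathbb E\langle W,S\rangle|\le2\varepsilon\,\mathbb E|\langle W,S'\rangle|+2\delta\,\mathbb E\sup_{w\in\mathcal W}|\langle w,S\rangle|,$$
where $S'=S(\omega,R_t')$ for a conditionally independent copy $R'_t$ of $R_t$.

*Proof.* Let $W'$ be the output when $R'_t$ replaces $R_t$. Condition on $\omega$, on all records and on $R'_t$. Then $X=\langle W,S\rangle$ and $X'=\langle W',S\rangle$ are $(\varepsilon,\delta)$-indistinguishable, and both are bounded by $b=\sup_w|\langle w,S\rangle|$. Integrating tail probabilities gives
$$\mathbb EX_+\le e^\varepsilon\,\mathbb EX'_++\delta b,\qquad \mathbb E(-X)_+\ge e^{-\varepsilon}\,\mathbb E(-X')_+-\delta b.$$
Hence $\mathbb EX\le\mathbb EX'+2\varepsilon\mathbb E|X'|+2\delta b$. After removing the conditioning, $\mathbb EX'=0$, and $(W',S)$ is distributed as $(W,S')$. The same argument applies to $-S$. ∎

**Lemma 4.3.** Let $z_1,\dots,z_n$ be independent samples from a signal $\theta$. Let $w\in\mathbb B$ be computed from the samples and independent randomness.

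1. We have $2\,\mathbb E\langle\theta,w\rangle=\sum_t\mathbb E\langle z_t-\theta,w\rangle$.
2. If $w$ is $(\varepsilon,\delta)$-DP with respect to $z_t$, then $\mathbb E\langle z_t-\theta,w\rangle\le2\varepsilon\,\mathbb E\|w\|/\sqrt d+4\delta$.

*Proof.* Fix a coordinate $i$. Let $q=\sqrt d\,\theta_i$ and $g(q)=\mathbb E[w_i\mid q]$. Differentiating the likelihood of the samples gives
$$(1-q^2)g'(q)=\mathbb E\Big[w_i\sum_t(\sqrt d\,z_{t,i}-q)\ \Big|\ q\Big].$$
Since $q$ is uniform on $[-1,1]$, integration by parts gives $\mathbb E(1-q^2)g'(q)=2\,\mathbb E\,qg(q)$. Summing over $i$ proves Item 1. Item 2 is Lemma 4.2 with $S=z_t-\theta$, which has norm at most 2 and conditional covariance at most $I/d$. ∎

### 4.2 Finding Flat Directions in the Batch Model

We next show that a private algorithm cannot find many independent directions on which a hidden matrix is small.

Fix an integer $L\ge1$ with $d\ge2L^2$, and let $p=\lfloor d/(2L^2)\rfloor$, so that $d/p\le4L^2$. Partition $[d]$ into *levels* $I_0,\dots,I_L$. Each of the first $L$ levels has size $p$, and the last has size $d-Lp\ge p$. Let $D$ be the diagonal matrix with entry $D_i=2^{-a}$ for $i\in I_a$.

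A *graded matrix* is $A=DU^\top$, where $U$ is a uniformly random orthogonal matrix with columns $u_1,\dots,u_d$. Its *flat subspace* is $\operatorname{span}\{u_i:i\in I_L\}$. A *sketch* of $A$ is $GA$ for a fresh standard Gaussian matrix $G\in\mathbb R^{d\times d}$. A *hint* is defined in the same way with $G\in\mathbb R^{3\times d}$. Recall that $K=\varepsilon T/\sqrt d$.

**Lemma 4.4.** Let $k\le m\le d$, and suppose that $\mu=\sqrt k/(100L^5K)\le1$. Let $A$ be a graded matrix. Each of $T$ records is, independently, a sketch of $A$ with probability $\mu$ and the zero matrix otherwise. An algorithm receives these records and one hint, and is $(\varepsilon,\delta)$-DP in the records for every value of the hint. If it outputs $Y\in\mathbb R^{d\times m}$ with columns in $\mathbb B$, then
$$k\,\mathbb E\sigma_k(Y)\le8L^2\sqrt k\ \mathbb E\|AY\|_F+\frac{5T\delta k\sqrt m}{K}+96L^5\sqrt{m/k}.$$

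*Proof.* Let $\sigma=\sigma_k(Y)$, which is at most $\bar\sigma=\sqrt{m/k}$. Let $\Pi$ project onto the top $k$ left singular vectors of $Y$, and set $M=\sigma\Pi$. Define
$$\tau_a=\frac1{|I_a|}\sum_{i\in I_a}\mathbb E\,u_i^\top Mu_i.$$
We show that these averages are nearly equal on adjacent levels.

*An identity.* Let $Z_0$ be the hint and $Z_1,\dots,Z_T$ the records. Fix $i\in I_a$ and $j\in I_{a+1}$. Rotate these two columns of $U$ through an angle $\varphi$, so that $\dot u_i=u_j$ and $\dot u_j=-u_i$ at $\varphi=0$. The distribution of $U$ is unchanged, so $\mathbb E\,u_i^\top Mu_j$ does not depend on $\varphi$.

Given $U$, a sketch or hint $Z$ has log-density $-\frac12\sum_l\|Zu_l\|^2/D_l^2$, up to a constant. Since $D_i=2D_j$, the derivative of this log-density at $\varphi=0$ is
$$\langle Zu_i,Zu_j\rangle(D_j^{-2}-D_i^{-2})=\frac32\cdot\frac{\langle Zu_i,Zu_j\rangle}{D_iD_j}.$$
As $M$ is bounded and the densities are Gaussian, we may differentiate under the integral sign. This gives
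$$\mathbb E\big[u_i^\top Mu_i-u_j^\top Mu_j\big]=\frac32\sum_{t=0}^T\mathbb E\Big[u_i^\top Mu_j\,\frac{\langle Z_tu_i,Z_tu_j\rangle}{D_iD_j}\Big].$$
Summing over $i\in I_a$ and $j\in I_{a+1}$, we obtain
$$|I_a||I_{a+1}|(\tau_a-\tau_{a+1})=\frac32\sum_{t=0}^T\mathbb E\langle M,S_t\rangle,\qquad S_t=\sum_{i,j}\frac{\langle Z_tu_i,Z_tu_j\rangle}{D_iD_j}\,u_iu_j^\top.\tag{3}$$

*Bounding the terms.* If $Z_t=GA$, the coefficient of $u_iu_j^\top$ in $S_t$ is the inner product of columns $i$ and $j$ of $G$. For a sketch, these coefficients have mean zero and variance $d$, and they are uncorrelated. Also, $\|S_t\|\le\|G\|^2$, and $\mathbb E\|G\|^2\le5d$ by Lemma A.1(3). For a zero record, $S_t=0$.

We have $\|M\|_F=\sigma\sqrt k$ and $\|M\|_*\le\bar\sigma k$. So for $t\ge1$, Lemma 4.2 with $\omega=(U,Z_0)$ gives
$$|\mathbb E\langle M,S_t\rangle|\le\mu\big(2\varepsilon\sqrt{dk}\ \mathbb E\sigma+10\,\delta\bar\sigma kd\big).$$
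For the hint, $\|S_0\|_*\le\|G\|_F^2/2$, and hence $|\mathbb E\langle M,S_0\rangle|\le3\bar\sigma d/2$. Substituting into (3) and using $\varepsilon T\sqrt d=Kd$,
$$|\tau_a-\tau_{a+1}|\le\frac{d}{p^2}\,\beta,\qquad\text{where }\ \beta=3\mu K\sqrt k\ \mathbb E\sigma+15T\mu\delta\bar\sigma k+3\bar\sigma.$$

*Summing over levels.* Let $P_0$ project onto $\operatorname{span}\{u_i:i\in I_0\}$. Then
$$k\,\mathbb E\sigma=\sum_a|I_a|\tau_a\le d\tau_0+\frac{Ld^2}{p^2}\beta\le4L^2\,\mathbb E\operatorname{tr}(MP_0)+16L^5\beta.$$
Since $\operatorname{tr}(\Pi P_0)\le k$ and $\sigma^2\Pi\preceq YY^\top$,
$$\operatorname{tr}(MP_0)\le\sqrt{k\,\sigma^2\operatorname{tr}(\Pi P_0)}\le\sqrt k\,\|P_0Y\|_F\le\sqrt k\,\|AY\|_F.$$
By the choice of $\mu$, the first term of $16L^5\beta$ is at most $\frac12k\,\mathbb E\sigma$. Moving it to the left side proves the lemma. ∎

### 4.3 Proof of Theorem 4.1

Let $\ell=\log_2^3d$. We first treat the range
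$$8\ell^3<K\le\sqrt d/(3\ell^3).\tag{4}$$
Let $m=2^{L-1}$ be the smallest power of two with $m^{3/2}\ge\ell^3K^2$. Then $m^{3/2}\le3\ell^3K^2$, and (4) implies
$$m\le K^2\le T,\qquad m^{3/2}\le K\sqrt d\le d,\qquad L^8=o(\ell^3).\tag{5}$$
Set $B=\lfloor T/m\rfloor$ and $\Delta=1/(6\sqrt m)$. The index $k$ ranges over the $L$ values $1,2,4,\dots,m$. Set $\mu_k=\sqrt k/(100L^5K)$. By (5), $\sum_k\mu_k\le1$.

> **Algorithm 1: The hard stream**
>
> 1. Draw independent signals $\theta_1,\dots,\theta_m$ and an independent graded matrix $A_k$ for each $k$.
> 2. For each phase $j\in[m]$ and each of its $B$ time steps $t$:
>    - Draw a sample $z_t$ from $\theta_j$.
>    - Choose index $k$ with probability $\mu_k$ and let $Z_t$ be a sketch of $A_k$. With the remaining probability, let $Z_t=0$.
>    - Send the loss $\displaystyle f_t(x)=\tfrac12(\Delta-\langle z_t,x\rangle)_++\tfrac12\,\frac{\|Z_tx\|}{\max\{\|Z_t\|,\sqrt d\}}$.

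Let $\bar x_j$ be the average output in phase $j$. For the analysis, we discard the averages that are heavily penalized. Draw one hint $\Gamma_k$ of each $A_k$, which the mechanism never sees. Let $c_j=1$ if $\|\Gamma_k\bar x_j\|\le24\Delta/\mu_k$ for all $k$, and let $c_j=0$ otherwise. Let $Y$ be the matrix with columns $y_j=c_j\bar x_j$.

The next three lemmas show, in turn, that low loss requires $Y$ to correlate with the signals, that correlation requires a large nuclear norm, and that the nuclear norm is small.

**Lemma 4.5.** The mechanism's expected total loss is at least $\frac B2\big(m\Delta-\sum_j\mathbb E\langle\theta_j,y_j\rangle\big)$.

*Proof.* Condition on the signals and the matrices $A_k$. Fix a point $x$ and consider a sketch $Z=GA_k$. By Lemma A.1, with probability at least $1/2$, both $\|Zx\|\ge\frac12\sqrt d\,\|A_kx\|$ and $\|Z\|\le3\sqrt d$. Together with Jensen's inequality, this shows that in phase $j$,
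$$\mathbb E[2f_t(x)]\ge F_j(x):=(\Delta-\langle\theta_j,x\rangle)_++\frac1{12}\sum_k\mu_k\|A_kx\|.$$
The loss $f_t$ is conditionally independent of $x_t$, and $F_j$ is convex. So the expected loss in phase $j$ is at least $\frac B2\mathbb EF_j(\bar x_j)$.

Since $\mathbb E\|\Gamma_kx\|\le\sqrt3\,\|A_kx\|$, Markov's inequality gives
$$\Delta\Pr[c_j=0\mid\bar x_j]\le\frac1{12}\sum_k\mu_k\|A_k\bar x_j\|.$$
Therefore
$$\mathbb EF_j(\bar x_j)\ge\mathbb E\big[c_j(\Delta-\langle\theta_j,\bar x_j\rangle)+(1-c_j)\Delta\big]=\Delta-\mathbb E\langle\theta_j,y_j\rangle.\qquad∎$$

**Lemma 4.6.** We have $\sum_j\mathbb E\langle\theta_j,y_j\rangle\le\frac{3K}m\,\mathbb E\|Y\|_*+2T\delta$.

*Proof.* Let $N=\mathbb E\|Y\|_*$. Define
$$R_j=\Big(\sum_{i<j}y_iy_i^\top\Big)^{1/2},\qquad E_j=R_{j+1}-R_j,\qquad b_j=\operatorname{tr}E_j.$$
The matrix square root is monotone, so $0\preceq E_j\preceq b_jI$. Also, $\sum_jb_j=\|Y\|_*$.

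We split $y_j$ into an old part and a new part. If $b_j=0$, then $y_j=0$, and we set $v_j=w_j=0$. Otherwise, let $H_j=R_j+b_jI$ and write
$$y_j=R_j^{1/2}v_j+w_j,\qquad v_j=R_j^{1/2}H_j^{-1}y_j,\qquad w_j=b_jH_j^{-1}y_j.$$
We have $y_jy_j^\top=R_jE_j+E_jR_j+E_j^2$ and $E_j^2\preceq b_jE_j$. Since $H_j$ commutes with $R_j$,
$$y_j^\top H_j^{-1}y_j\le\operatorname{tr}\big(H_j^{-1}(2R_j+b_jI)E_j\big)\le2b_j.$$
It follows that $\|v_j\|^2\le2b_j$ and $\|w_j\|^2\le2b_j^2$. Moreover, $\|w_j\|\le\|y_j\|\le1$.

The matrix $R_j$ is determined before phase $j$, so it is independent of $\theta_j$. Thus $\mathbb E\,\theta_j^\top R_j\theta_j\le N/(3d)$. By Cauchy–Schwarz and (5),
$$\sum_j\mathbb E\langle R_j^{1/2}\theta_j,v_j\rangle\le\sqrt{\frac{mN}{3d}}\,\sqrt{2N}\le\sqrt{\frac md}\,N\le\frac KmN.$$

The vector $w_j$ is an $(\varepsilon,\delta)$-DP function of the $B$ samples in phase $j$. All other randomness that it uses is independent of $\theta_j$ and of those samples. By Lemma 4.3,
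$$\sum_j\mathbb E\langle\theta_j,w_j\rangle\le\sum_jB\Big(\frac{\varepsilon\,\mathbb E\|w_j\|}{\sqrt d}+2\delta\Big)\le\frac{\sqrt2K}mN+2T\delta.\qquad∎$$

**Lemma 4.7.** We have $\mathbb E\|Y\|_*\le O(L^8K)+10\,T\delta\,m^{3/2}/K$.

*Proof.* Fix $k$. Given $A_k$ and $\bar x_j$, the vector $\Gamma_k\bar x_j$ is distributed as $\|A_k\bar x_j\|\,g$, where $g$ is a standard Gaussian in $\mathbb R^3$. Since $\mathbb E\|g\|^{-2}=1$, the definition of $c_j$ gives $\mathbb E\|A_ky_j\|^2\le(24\Delta/\mu_k)^2$. Hence
$$\mathbb E\|A_kY\|_F\le4/\mu_k=400L^5K/\sqrt k.$$

A batch algorithm can generate $Y$ from the input of Lemma 4.4 with $A=A_k$. It draws the signals, the samples, and the other matrices and hints itself. It uses record $t$ as $Z_t$ when that record is nonzero. Otherwise, it draws $Z_t$ conditioned on not choosing index $k$. It then runs the mechanism and computes $Y$. Each record affects one loss, so the algorithm is $(\varepsilon,\delta)$-DP. Lemma 4.4 gives
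$$k\,\mathbb E\sigma_k(Y)\le3200L^7K+5T\delta k\sqrt m/K+96L^5\sqrt{m/k}.$$
To finish, sum over $k$, using $\|Y\|_*\le\sum_kk\,\sigma_k(Y)$ and $\sqrt m\le K$. ∎

*Proof of Theorem 4.1.* Suppose first that (4) holds. By Lemmas 4.6 and 4.7, the choice of $m$, and (5),
$$\sum_j\mathbb E\langle\theta_j,y_j\rangle\le O(L^8K^2/m)+32T\delta\sqrt m\le\big(o(1)+0.032\big)\sqrt m\le m\Delta/2.$$
By Lemma 4.5, the mechanism's expected loss is at least $Bm\Delta/4$.

Let $V$ be the intersection of the $L$ flat subspaces. Its codimension is at most $L^2p\le d/2$. The point $u\in V$ given by Lemma 3.2 satisfies $\|A_ku\|\le2^{-L}\le1/m$ for all $k$. Its expected loss per step is therefore at most $\frac12(4/\sqrt d+1/m)=o(\Delta)$. We conclude that
$$\alpha=\Omega(Bm\Delta)=\Omega\Big(\frac T{\sqrt m}\Big)=\Omega\Big(\frac{(dT)^{1/3}}{\varepsilon^{2/3}\ell}\Big).$$

If $K>\sqrt d/(3\ell^3)$, shorten the horizon to $\lfloor d/(3\varepsilon\ell^3)\rfloor$. Then (4) holds, and we obtain $\alpha=\Omega(d^{2/3}/(\varepsilon\ell^2))$.

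If $K\le8\ell^3$, the first term in the theorem is $O(\sqrt d/\varepsilon)$. Send $n=\min\{T,\lceil\sqrt d/(20\varepsilon)\rceil\}$ losses $-\langle z_t,\cdot\rangle$, where the $z_t$ are samples from one signal $\theta$. By Lemma 4.3, $\mathbb E\langle z_t,x_t\rangle=\mathbb E\langle\theta,x_t\rangle\le1/10$. In contrast, $\mathbb E\langle z_t,\theta\rangle=1/3$. So $\alpha=\Omega(n)$, as required. ∎

## 5 Lower Bounds for Adaptive Streams

In this section, we show that the known rates for adaptive streams are optimal, even for linear losses.

**Theorem 5.1.** Let $d$ be sufficiently large, and let a mechanism be $(\varepsilon,\delta)$-DP and $(\alpha,T)$-accurate on adaptive streams.

1. If $\delta\le1/(1000T)$, then $\alpha=\Omega(\min\{d^{1/4}\sqrt{T/\varepsilon},\ T\})$.
2. If $\delta=0$, then $\alpha=\Omega(\min\{\sqrt{dT/\varepsilon},\ T\})$.

*Proof.* Set $B=\min\{T,\lceil\sqrt d/(20\varepsilon)\rceil\}$ for Item 1, and $B=\min\{T,\lceil d/(400\varepsilon)\rceil\}$ for Item 2. The adversary runs $m=\lfloor T/B\rfloor$ phases of length $B$, with a fresh signal $\theta_j$ in each.

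Let $h_j$ denote the sum of the gradients sent in phase $j$. At time $t$ in phase $j$, let $P_t$ project onto the span of $x_t$ and $h_1+\dots+h_{j-1}$. The adversary draws a sample $z_t$ from $\theta_j$ and sends the loss $\langle(I-P_t)z_t,\cdot\rangle$.

The mechanism's loss is zero, and each $h_j$ is orthogonal to the sum of its predecessors. The regret is therefore
$$\Big\|\sum_jh_j\Big\|=\Big(\sum_j\|h_j\|^2\Big)^{1/2}\ge\frac1{\sqrt m}\sum_j\langle h_j,\theta_j\rangle.$$
Step $t$ contributes $1/3-\mathbb E\|P_t\theta_j\|^2$ to $\mathbb E\langle h_j,\theta_j\rangle$. We show that $\mathbb E\|P_t\theta_j\|^2\le1/6$. This gives $\alpha\ge B\sqrt m/6$ and proves both items.

Fix the samples of the earlier phases. Each loss in phase $j$ is then a function of its own sample and of the outputs so far. By adaptive privacy, $P_t$ is an $(\varepsilon,\delta)$-DP function of the preceding samples in the phase, of which there are at most $B-1$.

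For Item 1, apply Lemma 4.3 to $w=P_tz_t$. The term for $z_t$ itself is $\mathbb E\|P_t(z_t-\theta_j)\|^2\le2/d$, and Lemma 4.3(2) bounds the others. Hence
$$\mathbb E\|P_t\theta_j\|^2=\mathbb E\langle\theta_j,w\rangle\le(B-1)(\varepsilon/\sqrt d+2\delta)+1/d\le1/6.$$

For Item 2, replacing the samples by fixed vectors makes $P_t$ independent of $\theta_j$. Since $P_t$ has rank at most 2, Lemma A.1(1) and group privacy give
$$\Pr[\|P_t\theta_j\|^2>1/8]\le4e^{\varepsilon(B-1)-d/32}=o(1).$$
The required bound follows because $\|\theta_j\|\le1$. ∎

## 6 Upper Bounds

### 6.1 Statements of Upper Bounds

**Theorem 6.1.** For all $d$, $T\ge2$ and $\rho>0$, there is a mechanism that is $\rho$-zCDP, even on adaptive streams, and $(\alpha,T)$-accurate on nonadaptive streams for
$$\alpha=O\big(\sqrt T+(dT\log T/\rho)^{1/3}\big).$$
It uses $O(T^3)$ subgradient evaluations. In particular, for $0<\delta\le1/2$, there is an $(\varepsilon,\delta)$-DP mechanism with
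$$\alpha=O\Big(\sqrt T+\frac{(dT\log T\log(1/\delta))^{1/3}}{\varepsilon^{2/3}}\Big).$$

The other upper bounds in Table 1 follow from standard minibatch gradient descent.

**Proposition 6.2.** On adaptive streams, regret $O\big((d\log(1/\delta))^{1/4}\sqrt{T/\varepsilon}\big)$ is attainable with $(\varepsilon,\delta)$-DP for $0<\delta\le1/2$. Regret $O(\sqrt{dT/\varepsilon})$ is attainable with $(\varepsilon,0)$-DP.

*Proof.* Let $\xi_1,\xi_2,\dots$ be independent noise vectors. In the first case, they are $\mathcal N(0,(2/\rho)I)$, with $\rho$ as in Lemma 2.2. In the second, they have density proportional to $e^{-\varepsilon\|\xi\|/2}$. Set $B=\lceil(\mathbb E\|\xi_1\|^2)^{1/2}\rceil$. If $B>T$, always output 0.

Otherwise, use $m=\lceil T/B\rceil$ batches and start at $y_1=0$. Output $y_j$ throughout batch $j$, and let $g_j$ be the sum of the batch's subgradients at $y_j$. Let $y_{j+1}$ be the projection of $y_j-\eta(g_j+\xi_j)$ onto $\mathbb B$. Given the previous noisy sums, a record affects only one $g_j$, and changes it by at most 2. This proves privacy.

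By the regret bound for gradient descent [Zin03], for every $u\in\mathbb B$,
$$\sum_j\langle g_j+\xi_j,y_j-u\rangle\le\frac1{2\eta}+\frac\eta2\sum_j\|g_j+\xi_j\|^2.$$
We have $\mathbb E\langle\xi_j,y_j\rangle=0$ and $\mathbb E\|\sum_j\xi_j\|\le B\sqrt m$. Taking $\eta=1/(B\sqrt m)$ gives expected regret $O(B\sqrt m)=O(\sqrt{BT})$. ∎

### 6.2 Gradient Descent with Replay

In this subsection, we prove Theorem 6.1. The mechanism has a step size $\eta$ and uses $m$ batches, where $2\le m\le T$. By padding, which at most doubles $T$, we assume that $T=mB$. Set
$$\lambda=m^{-3/2},\qquad s^2=12\eta^2\sqrt m/\rho,\qquad\sigma^2=s^2\lambda(2-\lambda),\qquad\gamma=\mathcal N(0,s^2I).$$

Let $F_j$ be the sum of $f_t+\operatorname{dist}(\cdot,\mathbb B)$ over batch $j$, and let $F_{<j}=F_1+\dots+F_{j-1}$. The function $F_j$ is convex and $2B$-Lipschitz. On $\mathbb B$ it equals the loss of the batch, and in general $F_j(y)$ is at least the loss of the projection of $y$ onto $\mathbb B$. We fix a subgradient map for each $f_t$ and for the distance function, and extend $\nabla$ linearly to weighted sums.

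> **Algorithm 2: Gradient descent with replay**
>
> **Procedure** $\mathsf{Descend}(y_1,H,F)$. For $i=1,\dots,m$, draw a fresh $\xi_i\sim\mathcal N(0,I)$ and set
> $$\psi_i=\tfrac1mF+\lambda\big(H+\tfrac{i-1}mF\big),\qquad y_{i+1}=(1-\lambda)\big(y_i-\eta\nabla\psi_i(y_i)\big)+\sigma\xi_i.$$
>
> **Mechanism.** Draw $y\sim\gamma$. For $j=1,\dots,m$:
>
> 1. *Rehearse.* Run $\mathsf{Descend}(y,F_{<j},0)$, obtaining $\hat y_1,\dots,\hat y_{m+1}$.
> 2. *Release.* Throughout batch $j$, output the projection of $\frac1m\sum_{i=1}^m\hat y_i$ onto $\mathbb B$.
> 3. *Update.* Run $\mathsf{Descend}(y,F_{<j},F_j)$ and replace $y$ by its last iterate.

The rehearsal predicts where the update will go before the batch has been seen.

**Lemma 6.3.** Algorithm 2 is $\rho$-zCDP on adaptive streams.

*Proof.* Treat all iterates as released. Everything before the challenge has the same distribution under both values of the hidden bit. Condition on it, which fixes the batch containing the challenge loss.

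That loss has weight at most $2/m$ in the $m$ steps of its own update. It has weight at most $\lambda$ in each of the other steps, of which there are at most $2m^2$. A step in which it has weight $a$ is a Gaussian mechanism with sensitivity at most $2\eta a$. By Lemma 2.2 and $\sigma^2\ge s^2\lambda$, the total privacy parameter is at most
$$\frac{4\eta^2}{2\sigma^2}\Big(\frac4m+2m^2\lambda^2\Big)\le\frac{12\eta^2}{s^2\lambda m}=\rho.\qquad∎$$

For accuracy, we work with distributions. Let $W_2$ be the Wasserstein distance, so that $W_2^2(\pi,\nu)$ is the minimum of $\mathbb E\|X-V\|^2$ over couplings of $X\sim\pi$ and $V\sim\nu$. Write $\operatorname{KL}(\nu)$ for the relative entropy of $\nu$ with respect to $\gamma$. Let $\mathcal P$ be the set of distributions with finite second moment and finite $\operatorname{KL}$.

We use one known inequality. It is the evolution variational inequality for the Ornstein–Uhlenbeck flow [AGS08, Section 11.2], in the integrated form of [DS08, Proposition 3.1], at time $-\ln(1-\lambda)$.

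**Lemma 6.4 ([AGS08, DS08]).** Let $X\sim\pi$ have finite second moment. Let $\mu$ be the distribution of $(1-\lambda)X+\sigma\xi$, where $\xi\sim\mathcal N(0,I)$ is independent of $X$. Then $\mu\in\mathcal P$, and for every $\nu\in\mathcal P$,
$$W_2^2(\mu,\nu)\le(1-\lambda)W_2^2(\pi,\nu)+2\lambda s^2\big(\operatorname{KL}(\nu)-\operatorname{KL}(\mu)\big).$$

The next lemma is the main step. The noise enters its bound only through one entropy term, however many steps are taken. We write $\phi(\nu)$ for $\mathbb E_{V\sim\nu}\phi(V)$.

**Lemma 6.5.** Let $\phi_1,\dots,\phi_n$ be fixed convex Lipschitz functions with partial sums $\Phi_i$, where $\Phi_0=0$. Suppose that each $\psi_i=\phi_i+\lambda\Phi_{i-1}$ is $\Lambda$-Lipschitz. Let $y_1\sim\gamma$ and $y_{i+1}=(1-\lambda)(y_i-\eta\nabla\psi_i(y_i))+\sigma\xi_i$. Then for every $\nu\in\mathcal P$,
$$\sum_{i=1}^n\mathbb E\phi_i(y_i)\le\Phi_n(\nu)+\frac{s^2}\eta\operatorname{KL}(\nu)+\frac{n\eta\Lambda^2}2.$$

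*Proof.* Let $\mu_i$ be the distribution of $y_i$, and let $\pi_i$ be that of $y_i-\eta\nabla\psi_i(y_i)$. Set $\pi_0=\gamma$. The noise step preserves $\gamma$, so every $\mu_i$ is obtained from $\pi_{i-1}$ as in Lemma 6.4. Define
$$\mathcal D=\frac{W_2^2}{2\eta},\qquad\mathcal F_i(\nu)=\Phi_i(\nu)+\frac{s^2}\eta\operatorname{KL}(\nu),\qquad a_i=\sum_{l\le i}\Big(\phi_l(\mu_l)-\frac{\eta\Lambda^2}2\Big).$$
We prove by induction that
$$\mathcal D(\pi_i,\nu)\le\mathcal F_i(\nu)-a_i\qquad\text{for all }\nu\in\mathcal P.\tag{6}$$
Since $\mathcal D\ge0$, the case $i=n$ gives the lemma. The case $i=0$ is Lemma 6.4 with $\pi=\mu=\gamma$.

Let $i\ge1$. By convexity, for every point $v$,
$$\|y_i-\eta\nabla\psi_i(y_i)-v\|^2\le\|y_i-v\|^2+2\eta\big(\psi_i(v)-\psi_i(y_i)\big)+\eta^2\Lambda^2.$$
Average this over an optimal coupling of $\mu_i$ and $\nu$, and bound $\mathcal D(\mu_i,\nu)$ by Lemma 6.4. We obtain
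$$\mathcal D(\pi_i,\nu)\le(1-\lambda)\mathcal D(\pi_{i-1},\nu)+\lambda\big(\mathcal F_{i-1}(\nu)-\mathcal F_{i-1}(\mu_i)\big)+\phi_i(\nu)-(a_i-a_{i-1}).$$

We now use the induction hypothesis twice. Applied to $\nu$, it bounds $\mathcal D(\pi_{i-1},\nu)$. Applied to the iterate's own distribution $\mu_i$, it gives $\mathcal F_{i-1}(\mu_i)\ge a_{i-1}$. The first two terms on the right therefore sum to at most $\mathcal F_{i-1}(\nu)-a_{i-1}$, and (6) follows. ∎

**Lemma 6.6.** On every fixed stream, the expected regret of Algorithm 2 is at most
$$\frac1{2\eta}+\eta\Big(\frac{25T^2}m+\frac{12d\sqrt m\,(1+\ln m)}\rho\Big).$$

*Proof.* We first bound the loss of the update iterates. Together, the updates form one run of the process in Lemma 6.5, with $n=m^2$ and with $\phi_i=F_j/m$ during update $j$. We may take $\Lambda=4B/\sqrt m$, since $2B/m+2\lambda T\le4B/\sqrt m$.

Fix $u\in\mathbb B$ and let $\nu=\mathcal N(u,(s/m)^2I)$. Then
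$$\operatorname{KL}(\nu)\le\frac1{2s^2}+d\ln m,\qquad\Phi_n(\nu)-\sum_tf_t(u)\le2Bs\sqrt d\le\eta B^2+\frac{s^2d}\eta.$$
Since $n\eta\Lambda^2/2=8\eta BT$, Lemma 6.5 gives
$$\sum_{i=1}^n\mathbb E\phi_i(y_i)-\sum_tf_t(u)\le\frac1{2\eta}+9\eta BT+\frac{s^2d}\eta(1+\ln m).\tag{7}$$

Next, we compare the rehearsal $(\hat y_i)$ and the update $(y_i)$ within batch $j$. They start at the same point. Only their marginal distributions matter here, so we couple them to use the same noise. Let $r_i=\|y_i-\hat y_i\|$.

Subgradients of the convex function $F_{<j}$ are monotone and have norm at most $2T$. The function $F_j$ has weight at most $2/m$ and is $2B$-Lipschitz. Hence
$$r_{i+1}\le\sqrt{r_i^2+(4\eta\lambda T)^2}+4\eta B/m.$$
By induction, $r_{i+1}\le4\eta\lambda T\sqrt i+4\eta Bi/m\le8\eta B$ for $i\le m$. By convexity, the mechanism's expected loss on batch $j$ is at most
$$\frac1m\sum_{i=1}^m\mathbb EF_j(\hat y_i)\le\frac1m\sum_{i=1}^m\mathbb EF_j(y_i)+16\eta B^2.$$
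Summing over $j$ adds $16\eta BT$ to the right side of (7). Substituting $B=T/m$ and the value of $s^2$ completes the proof. ∎

*Proof of Theorem 6.1.* Let $m^*=(\rho T^2/(d\ln T))^{2/3}$, so that the claimed regret is $O(\sqrt T+T/\sqrt{m^*})$. If $m^*\le2$, always output 0. Otherwise, run Algorithm 2 with $m=\min\{T,\lceil m^*\rceil\}$ and with the value of $\eta$ that minimizes the bound in Lemma 6.6. The expected regret is
$$O\Big(\sqrt{T^2/m+d\sqrt m\,\ln T/\rho}\Big)=O\Big(\sqrt{T+T^2/m^*}\Big).$$
Privacy follows from Lemmas 6.3 and 2.2. There are $2m^2$ steps, and each uses $O(T)$ subgradients. ∎

## A Standard Probability Bounds

**Lemma A.1.**

1. For a signal $\theta$, a fixed unit vector $v$ and $a>0$, we have $\Pr[\langle\theta,v\rangle>a]\le e^{-a^2d/2}$.
2. Let $\bar\theta=m^{-1/2}\sum_{j\le m}\theta_j$ for $m\ge1$ independent signals. For every orthogonal projector $Q$, we have $\operatorname{Var}(\bar\theta^\top Q\bar\theta)\le2/(9d)$.
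3. A standard Gaussian matrix $G\in\mathbb R^{q\times d}$ satisfies $\mathbb E\|G\|\le\sqrt q+\sqrt d$ and $\operatorname{Var}\|G\|\le1$.
4. For a standard Gaussian $g\in\mathbb R^q$, any $b\in\mathbb R^q$ and $a>0$, we have $\Pr[\|b+g\|\le a]\le e^{a^2/2}\,2^{-q/2}$.

*Proof.* Item 1 is Hoeffding's inequality. For Item 2, the coordinates of $\bar\theta$ are independent and symmetric, with variance $1/(3d)$ and fourth moment at most $3/(3d)^2$. Expanding the quadratic form bounds its variance by $2\|Q\|_F^2/(3d)^2$. Item 3 follows from the standard bound on the expected norm [Ver18, Section 7.3] and the Gaussian Poincaré inequality. Item 4 follows from Markov's inequality and $\mathbb E\,e^{-\|b+g\|^2/2}=2^{-q/2}e^{-\|b\|^2/4}$. ∎
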